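\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\gen}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\title{On the stationary current and the formation of a single jam in one-dimensional exclusion processes with random local drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the simple exclusion process on a ring of $N$ sites with independent, identically distributed, uniformly elliptic jump rates on the bonds. The mean drift points to the right, but some bonds favor the left. Let $\lambda$ be the tail exponent of the associated random walk in random environment. At every particle density in $(0,1)$ we show that the stationary current is asymptotic to the smallest capacity of a single trap, and we compute this capacity. The current is therefore of exact order $N^{-1/(2\lambda)}$. For non-arithmetic disorder, the rescaled inverse current converges to a Fr\'echet law of index $2\lambda$ that does not depend on the density, and all but $o(N)$ particles stand in one jam. This proves predictions of Juh\'asz, Santen, and Igl\'oi.
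\end{abstract}

\section{Introduction}

In the \emph{simple exclusion process} on a ring, particles jump between neighboring sites, and jumps to occupied sites are suppressed. If the rates are biased, the stationary state carries a \emph{current}. Quenched disorder can change this state completely. When the random rates are attached to the particles, the stationary measure is explicit, and a jam behind the slowest particle forms by the mechanism of Bose--Einstein condensation \cite{Eva96,KF96}. When they are attached to the lattice, no formula for the stationary measure is known in general; see the review \cite{Kru00}.

The effect is strongest if the local drift takes both signs, because stretches of reversed drift act as \emph{traps}. Tripathy and Barma \cite{TB98} found, by simulations and heuristic arguments, that the current then decays like a power of the system size $N$. Juh\'asz, Santen, and Igl\'oi \cite{JSI06} made this precise with a phenomenological barrier theory; see also \cite{Juh07,Juh11}. Let $\rho$ be the ratio of the left to the right jump rate on a bond, and let $\lambda>0$ solve $\EE\rho^\lambda=1$. The theory predicts that one barrier determines the current, that the inverse current is of order $N^{1/(2\lambda)}$ with a Fr\'echet distribution, and that almost all particles queue behind this barrier. The factor $1/2$ in the exponent arises because a trap is half filled, as in the exact solution for a homogeneous reversed bias \cite{BECE00}.

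The rigorous literature gives bounds in one direction. Chayes and Liggett \cite{CL07} showed that such disorder rules out a stationary current on $\Z$. Schmid \cite{Sch19} and Lacoin and Yang \cite{LY24} bounded the flow through a trap from above in order to bound mixing times from below, for rates attached to the sites. The estimate in \cite{LY24} is the closest earlier result: it has the predicted exponent, up to logarithmic factors. We know of no published lower bound on the current with this exponent, and of no proof of a limit law or of the formation of a single jam.

Here we prove these predictions. To each deep trap we attach an explicit time $\tau$, and we show that the inverse current is asymptotic to the largest $\tau$ on the ring. The time $\tau$ is the geometric mean of the resistances met by one particle and by one hole, divided by a factor that records the number fluctuations of an ideal Fermi gas in the trap. It follows that the current has exact order $N^{-1/(2\lambda)}$. If $\ln\rho$ is non-arithmetic, we also obtain the Fr\'echet law, including its constant, and the single jam. For arithmetic laws we do not prove these last two statements.

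The strategy comes from Pechmann's work on Bose--Einstein condensation among soft Poisson obstacles \cite{Pec20}, which builds on the gap condition of \cite{KPS20}. There, the longest obstacle-free interval exceeds the second longest by an amount of order one. Decoupling the intervals by boundary conditions gives eigenvalue bounds sharp enough to detect this difference, and the resulting gap puts the condensate into one state. In our setting $\ln\tau$ replaces the length of an interval, and capacities replace local ground-state energies. Open and closed boundaries take the roles of Dirichlet and Neumann conditions. Other ingredients also have precedents. Capacities of finite boxes are used for totally asymmetric dynamics in \cite{BB18}. Poisson statistics of deep traps are familiar for a single walker \cite{ESZ09,DG12}. The proof of Proposition~\ref{P:cap} is in the spirit of the resolvent approach to metastability \cite{LMS}, with a test measure of mean-field type (compare \cite{Juh11}). The paths in the appendix refine the usual moving particle argument for bounded disorder \cite{Qua06}.

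Section~\ref{S:model} contains the model and the definition of the times $\tau$. Their order statistics are determined in Section~\ref{S:env}. In Section~\ref{S:bounds} we compute the capacity of one trap and bound the current of the ring from below. These facts are combined in Section~\ref{S:main} to give our main results, Theorem~\ref{T:main} and Corollaries~\ref{C:law} and~\ref{C:jam}. Appendix~\ref{S:app} treats the stretches between deep traps.

\section{Preliminaries and model}\label{S:model}

Fix $\alpha,\vartheta\in(0,1/2)$. Let $(p_x,q_x)$, $1\le x\le N$, be i.i.d.\ pairs in $[\alpha,1]^2$ whose law does not depend on $N$, and extend them periodically to $\Z$. We write $\PP$ for the law of this \emph{environment}, set $\rho_x:=q_x/p_x$, and assume throughout that
\[
\EE\ln\rho_1<0,\qquad \PP(\rho_1>1)>0 .
\]
By strict convexity there are unique $\lambda,\kappa>0$ with
\[
\EE\rho_1^{\lambda}=1,\qquad \EE\rho_1^{\lambda/2}=\e^{-\lambda\kappa}.
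\]
The disorder is \emph{non-arithmetic} if $\PP(\ln\rho_1\in d\Z)<1$ for all $d>0$. The \emph{potential} is defined by $V(0)=0$ and $V(x+1)-V(x)=\ln\rho_x$. Its increments are bounded by $K:=\ln(1/\alpha)$. The \emph{rise} of an interval $[x,y]$ is $V(y)-V(x)$. Intervals of sites and bonds are always intervals of integers.

Bond $x$ joins the sites $x$ and $x+1$. A particle crosses it to the right at rate $p_x$ and to the left at rate $q_x$, provided that the target site is empty. We place $k=k_N$ particles on $\Z/N\Z$, where $\vartheta N\le k\le(1-\vartheta)N$, and denote the occupation variables by $\eta_x$. The chain is irreducible. With $\nu$ its stationary measure, the \emph{stationary current} is
\[
J_N:=\nu\big[p_x\eta_x(1-\eta_{x+1})-q_x\eta_{x+1}(1-\eta_x)\big],
\]
which does not depend on $x$.

All statements are meant for large $N$. The positive constants $c,C$ may change from line to line and depend on fixed parameters, but not on $N$, $k$, or the realization of the environment. We write $\eta+x$ and $\eta-x$ for $\eta$ with a particle added or removed at $x$, and $|\eta|$ for the number of particles.

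A \emph{height function} assigns integers $u(x)$ to the bonds so that $u(x-1)-u(x)=\eta_x$. On the ring, $u(x+N)=u(x)-k$. Each bond of the ring carries independent Poisson clocks: an \emph{up-clock} of rate $p_x$ and a \emph{down-clock} of rate $q_x$. When they ring, $u(x)$ is replaced by
\begin{equation}\label{update}
\min\{u(x-1),u(x+1)+1\}\quad\text{and}\quad\max\{u(x-1)-1,u(x+1)\},
\end{equation}
respectively. This realizes the exclusion process, and $u_t(x)-u_0(x)$ is the net number of right jumps across $x$. If the particle at $y$ is given the label $u(y-1)$, then labels are conserved, and lowering the height function moves every labeled particle weakly to the left.

On an interval of sites $I=(a,b]$ with $b-a<N$ we use the same clocks to define two more processes, with heights on the bonds $a,\dots,b$. Both follow \eqref{update} for $a<x<b$.
\begin{itemize}
\item In the \emph{closed process}, $u(a)$ and $u(b)$ are frozen. For a given particle number it is reversible for $\pi(\eta)\propto\exp(-\sum_x\eta_xV(x))$.
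\item In the \emph{open process}, the up-clock at $a$ sets $u(a):=u(a+1)+1$, the up-clock at $b$ sets $u(b):=u(b-1)$, and the down-clocks at $a$ and $b$ are ignored. This amounts to the convention $\eta_a=1$, $\eta_{b+1}=0$. Its stationary current $j(I)$ is the \emph{capacity} of $I$.
\end{itemize}

\begin{lemma}[Bracketing]\label{L:mon}
\begin{enumerate}
\item[(i)] Two copies of the same process that are initially ordered remain ordered. This stays true if some up-clocks are erased in the lower copy.
\item[(ii)] A closed process that starts below the ring process stays below it as long as it does so at the bonds $a$ and $b$.
\item[(iii)] An open process on $I$ that starts above the ring process, the closed process on $I$, or an open process on $I'\supset I$ stays above it. In particular, $J_N\le j(I')\le j(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
All updates are monotone maps. Up-clocks never lower a height, and down-clocks never raise one. At $a$ and $b$, the open up-update retains only one of the two terms of the minimum in \eqref{update}. This gives the orderings. The inequalities for the currents follow by dividing the heights by $t\to\infty$.
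\end{proof}

\begin{lemma}\label{L:corr}
Let $\gen$ generate the open process on $I=(a,b]$. There is a function $\varphi(u)=u(a)+\psi(\eta)$ that is nondecreasing in $u$ and satisfies $\gen\varphi=j(I)$ and $|\psi|\le b-a$. A right jump increases $\varphi$ by an amount in $[0,1]$.
\end{lemma}
\begin{proof}
By irreducibility, the equation $\gen\psi=j(I)-p_a(1-\eta_{a+1})$ has a solution with stationary mean zero. Then $\varphi(u)=\lim_{t\to\infty}(\mathbf E_u[u_t(a)]-j(I)t)$, where $\mathbf E$ is the expectation over the clocks. By Lemma~\ref{L:mon}(i) this is nondecreasing in $u$. The bounds follow from monotonicity and $\varphi(u+1)=\varphi(u)+1$.
\end{proof}

We use the following scales, whose exponents are not optimized:
\[
r:=\lceil(\ln N)^{1/3}\rceil,\quad \ell:=\lceil(\ln N)^2\rceil,\quad w:=\ell^2,\quad L:=\ell^4,\quad R:=\ell^5,
\]
\[
\sigma:=N^{1/(2\lambda)},\quad \sigma_0:=\sigma\ell^{-80},\quad h:=\ln\sigma_0,\quad t_0:=R^{15}\sigma_0=\sigma\ell^{-5}.
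\]
Observe that $\e^{-cr}$ decays faster than any power of $\ell$, while $\e^{Cr^2}=N^{o(1)}$. The resistances met by a hole that leaves $x$ to the left and by a particle that leaves $x$ to the right are
\[
A_x:=\sum_{y=x-\ell}^{x-1}\frac{\e^{V(x)-V(y+1)}}{p_y},\qquad
B_x:=\sum_{y=x}^{x+\ell-1}\frac{\e^{V(y)-V(x)}}{p_y}.
\]
They are independent, identically distributed, and at least $1$. We put $S_x:=(A_xB_x)^{1/2}$.

\begin{definition}
A site $o$ is a \emph{center} if $S_o\ge\sigma_0$, $A_o\ge B_o$, and $A_x<B_x$ for $o-r\le x<o$.
\end{definition}

One always has $A_{x+1}\le2A_x/\alpha$ and $B_x\le2B_{x+1}/\alpha$. Every center therefore satisfies
\begin{equation}\label{balanced}
\alpha S_o/2\le B_o\le A_o\le 2S_o/\alpha .
\end{equation}

Let $v=(v_x)_{x\in\Z}$ take values in $[-\infty,\infty]$ and satisfy $\sum_{x\ge0}\e^{-v_x}+\sum_{x<0}\e^{v_x}<\infty$. Take independent Bernoulli variables $\xi_x$ with the Fermi--Dirac means $(1+\e^{v_x})^{-1}$, let $P_v$ be the law of $\sum_{x\ge0}\xi_x-\sum_{x<0}(1-\xi_x)$, and set
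\[
\chi(v):=\frac{\sum_iP_v(i)P_v(i+1)}{\sum_iP_v(i)^2}.
\]
If $\gamma$ is the variance of $\xi_0$, then $\gamma\le\chi(v)\le1$. The upper bound is the Cauchy--Schwarz inequality. For the lower bound, let $d_i$ be the probability that the difference of two independent copies of the sum without $\xi_0$ equals $i$. The numerator is at least $\gamma d_0+(1-2\gamma)d_1$, the denominator equals $(1-2\gamma)d_0+2\gamma d_1$, and $\gamma\le1/4$.

\begin{definition}
For a center $o$, define the \emph{Fermi level} $\mu_o:=V(o)+\frac12\ln(B_o/A_o)$. Let $\chi_o:=\chi(v)$, where $v_x=V(o+x)-\mu_o$ for $|x|\le r$ and $v_x=\pm\infty$ for $\pm x>r$. The \emph{passage time} of $o$ is
\[
\tau_o:=S_o/\chi_o .
\]
We write $\tau^{(1)}\ge\tau^{(2)}\ge\dots$ for the passage times of the centers on the ring, continued by zeros, and $o^{(1)}$ for a center with passage time $\tau^{(1)}$ (an arbitrary site if there is no center).
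\end{definition}

By \eqref{balanced} and the bounds on $\chi$,
\begin{equation}\label{chibound}
\alpha/6\le\chi_o\le1 .
\end{equation}

\section{Properties of the random potential}\label{S:env}

For events that involve at most $N$ consecutive bonds we may take the environment to be i.i.d.\ on $\Z$. Markov's inequality gives
\begin{equation}\label{chernoff}
\PP(V(x)>y)\le\e^{-\lambda y},\qquad \PP(V(x)>-\kappa x)\le\e^{-\lambda\kappa x/2}\qquad(x\ge1).
\end{equation}
Thus $B^\infty:=\sum_{y\ge0}\e^{V(y)}/p_y$ is almost surely finite, and the terms with $y\ge n$ sum to more than $1$ with probability at most $C\e^{-cn}$. For non-arithmetic disorder, the theorem of Kesten and Goldie \cite{Kes73,Gol91} states that
\begin{equation}\label{kesten}
\lim_{t\to\infty}t^\lambda\,\PP(B^\infty>t)=c_0\in(0,\infty).
\end{equation}

\begin{lemma}\label{L:tail}
For all $t>0$ we have $\PP(B^\infty\ge t)\le Ct^{-\lambda}$. For $t\ge N^{1/(4\lambda)}$ and $1\le x\le3R$,
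\begin{equation}\label{joint}
\PP\big(B_0\ge t,\ B_x\ge\e^{-\kappa\min\{x,r\}}t\big)\le Ct^{-\lambda}\e^{-\lambda\kappa\min\{x,r\}/2}.
\end{equation}
The same bound holds for $(A_0,A_{-x})$.
\end{lemma}
\begin{proof}
For $i\in\Z$, let $n_i$ count the $x\ge0$ with $V(x)\in[i,i+1)$. Since $\e^{\lambda V}$ is a martingale, $\PP(n_i\ge1)\le\e^{-\lambda i}$. The strong Markov property and \eqref{chernoff} then give $\PP(n_i>y)\le C\e^{-\lambda i-cy}$ for $y\ge0$. If $B^\infty\ge t$, then $n_i>ct\e^{-i}/(1+(i-\ln t)^2)$ for some $i$. Summing over $i$ proves the first claim.

For \eqref{joint} we may replace $B_0$ and $B_x$ by the larger infinite sums. Then $B_0=B'+\e^{V(x)}B_x$, where $B'\le B_0$ and $(B',V(x))$ is independent of $B_x$. Put $\beta:=\e^{-\kappa\min\{x,r\}}$. Distinguishing whether $B'\ge t/2$ or not, we bound the probability by
\[
Ct^{-\lambda}(\beta t)^{-\lambda}+Ct^{-\lambda}\,\EE\min\{\beta^{-\lambda},\e^{\lambda V(x)}\}.
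\]
The expectation is at most $\beta^{-\lambda/2}\e^{-\lambda\kappa x}\le\beta^{\lambda/2}$, and also $(\beta t)^{-\lambda}\le\beta^{\lambda/2}$. Reversing the order of the bonds gives the claim for $A$.
\end{proof}

\begin{definition}
The environment is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(E1)] $V(y)-V(x)\le-\kappa(y-x)$ whenever $y-x\ge\ell$.
\item[(E2)] No interval of $2R$ sites contains three disjoint intervals of rise larger than $h$.
\item[(E3)] $\sigma/\ell\le\tau^{(1)}\le\sigma\ell$.
\item[(E4)] $A_{o-x}\le\e^{-\kappa r}\sigma_0$ and $B_{o+x}\le\e^{-\kappa r}\sigma_0$ for every center $o$ and all $r<x\le3R$.
\end{enumerate}
An interval is \emph{shallow} if none of its subintervals has rise larger than $2h$.
\end{definition}

Distinct centers are more than $r$ apart by definition. In a good environment they are more than $3R$ apart, by \eqref{balanced} and (E4).

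\begin{lemma}\label{L:geom}
Assume (E1).
\begin{enumerate}
\item[(i)] If $[x,y]$ has rise $H>2h$, there is a center $o$ with $S_o\ge\e^{H/2}$ and $|o-x|<\ell$. Hence an interval at distance at least $\ell$ from all centers is shallow.
\item[(ii)] If $A_o,B_o\ge N^{1/(4\lambda)}$, then for $|x-o|\le r+1$,
\[
A_x=(1+O(N^{-c}))\,\e^{V(x)-V(o)}A_o,\qquad B_x=(1+O(N^{-c}))\,\e^{V(o)-V(x)}B_o .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x'$ minimize $V$ on $(-\infty,x]$ and let $y'$ maximize $V$ on $[y,\infty)$. By (E1) these sites exist and $y'-x'<\ell$. We have $A_{x'},B_{y'}\le\ell/\alpha$, and $A_zB_z\ge\e^{H}>\sigma_0^2$ for all $z\in[x',y']$. In particular $A_{y'}>B_{y'}$. Let $o$ be the first site of $[x',y']$ with $A_o\ge B_o$. From $\sigma_0\le A_o\le(2/\alpha)^{o-x'}\ell/\alpha$ we get $o-x'>r$, so $o$ is a center.

(ii) By (E1), $A_{x+1}=\rho_xA_x+O(1)$ and $B_x=\rho_xB_{x+1}+O(1)$. Iterating at most $r+1$ times produces a relative error of at most $\e^{Cr}N^{-1/(4\lambda)}$.
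\end{proof}

\begin{prop}\label{P:good}
We have $\lim_{s\to\infty}\liminf_{N\to\infty}\PP(1/s\le\tau^{(1)}/\sigma\le s)=1$. The environment is good with probability tending to one.
\end{prop}
\begin{proof}
It suffices to check (E1) for $\ell\le y-x<2\ell$ and to add up. By \eqref{chernoff} it therefore fails with probability at most $\e^{-c\ell}$. Condition (E2) fails with probability at most $N(4R^2\sigma_0^{-\lambda})^3=N^{-1/2+o(1)}$. For (E4) we use \eqref{balanced}, the independence of the bonds on the two sides of a site, and Lemma~\ref{L:tail} with $t=\alpha\sigma_0/2$. The failure probability is at most $CNR\sigma_0^{-2\lambda}\e^{-cr}\to0$.

It remains to prove the first claim, which also gives (E3). By \eqref{balanced}, \eqref{chibound}, and Lemma~\ref{L:tail},
\[
\PP(\tau^{(1)}>s\sigma)\le N\,\PP(B_0\ge cs\sigma)^2\le Cs^{-2\lambda}.
\]
Let $\widetilde\PP$ be the i.i.d.\ law on $\Z$ under which each bond is tilted by the density $\rho_x^\lambda$. Under $\widetilde\PP$ the potential has positive drift. A change of measure at the first passage above $H$ shows that $V$ exceeds $H$ before returning to $(-\infty,0]$ with $\PP$-probability at least
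\[
\e^{-\lambda(H+K)}\,\widetilde\PP(V(x)>0\text{ for all }x\ge1)=c\e^{-\lambda H}.
\]
The excursions between weak descending ladder times are i.i.d.\ and have finite mean length. With probability tending to one, the first $\lfloor cN\rfloor$ of them lie in $[0,N]$. Taking $H=2\ln(\sigma/s)$ and using Lemma~\ref{L:geom}(i), we obtain $\PP(\tau^{(1)}<\sigma/s)\le\exp(-cs^{2\lambda})+o(1)$.
\end{proof}

For non-arithmetic disorder, put $V^*:=\max_{x<0}V(x)$ and
\begin{equation}\label{cstar}
c_*:=\lambda c_0^2\;\widetilde\EE\Big[\one_{\{V^*<0\}}\int_{V^*}^0\chi(V-\mu)^{-2\lambda}\,\mathrm d\mu\Big].
\end{equation}
This constant is positive, because $V$ has positive drift under $\widetilde\PP$. It is finite, because $V^*\ge-K$ and $\chi(V-\mu)\ge\alpha/6$ for $-K\le\mu\le0$. The next result is the counterpart of \cite[Proposition 3.4]{Pec20}.

\begin{prop}\label{P:poisson}
Let the disorder be non-arithmetic. The points $\tau_o/\sigma$, where $o$ runs over the centers on the ring, converge in law to a Poisson point process on $(0,\infty]$ that has on average $c_*s^{-2\lambda}$ points above $s$. In particular, for $s>0$ and $y\ge1$,
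\[
\PP(\tau^{(1)}\le s\sigma)\to\exp(-c_*s^{-2\lambda}),\qquad \PP(\tau^{(1)}>y\tau^{(2)})\to y^{-2\lambda}.
\]
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{intensity}
N\,\PP(0\text{ is a center and }\tau_0>s\sigma)\to c_*s^{-2\lambda}.
\end{equation}
Put $s_0:=\alpha^2s/12$. By \eqref{balanced} and \eqref{chibound}, the event is contained in $F:=\{A_0,B_0>s_0\sigma\}$.

For fixed $n$ we have $B_0=O(1)+\e^{V(n)}B'$, where $B'$ is independent of the bonds $0,\dots,n-1$ and is distributed as the sum of the first $\ell-n$ terms of $B^\infty$. By \eqref{kesten}, for bounded measurable $f$ and $y>0$,
\[
\sigma^\lambda\,\EE\big[f(V(1),\dots,V(n));B_0>y\sigma\big]\to c_0y^{-\lambda}\,\widetilde\EE f(V(1),\dots,V(n)).
\]
The same holds, independently, for $A_0$ and the bonds to the left of $0$. Since $\sigma^{2\lambda}=N$, the distribution of $(A_0/\sigma,B_0/\sigma,(V(x))_{|x|\le n})$ under the finite measure $N\PP(\,\cdot\cap F)$ converges weakly to the corresponding marginal of
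\begin{equation}\label{limitmeasure}
c_0^2\lambda^2(\mathsf{ab})^{-\lambda-1}\one_{\{\mathsf a,\mathsf b>s_0\}}\,\mathrm d\mathsf a\,\mathrm d\mathsf b\otimes\widetilde\PP .
\end{equation}
Next apply \eqref{joint} with $t=s_0\sigma$, together with Lemma~\ref{L:geom}(ii). Outside a set of $N\PP(\,\cdot\cap F)$-measure $C\e^{-cn}+o(1)$, condition (E1) holds and
\[
\max\{\e^{-V(x)},\e^{V(-x)}\}\le2\e^{-\kappa x}\qquad(n\le x\le r).
\]
The weak convergence therefore extends to the sequences $(\e^{\mp V(\pm x)}\one_{\{x\le r\}})_{x\ge1}$ in the norm of summable sequences. The quantities $\chi_0$ and $\max_{-r\le x<0}V(x)$ are continuous functions of these sequences and of $\mu_0$.

By Lemma~\ref{L:geom}(ii), $A_x/B_x=(1+o(1))\e^{2(V(x)-\mu_0)}$ uniformly in $|x|\le r$. In the variables $\mathsf a=S\e^{-\mu}$, $\mathsf b=S\e^\mu$, the event in \eqref{intensity} thus becomes
\[
\{V^*<\mu\le0,\ S>s\chi(V-\mu)\}
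\]
in the limit. The sets $\{\mu=V^*\}$, $\{\mu=0\}$, and $\{S=s\chi(V-\mu)\}$ are null for \eqref{limitmeasure}, so we may pass to the limit. On this event $\mathsf a,\mathsf b>s_0$ holds automatically, and the first factor of \eqref{limitmeasure} equals $2\lambda^2c_0^2S^{-2\lambda-1}\,\mathrm dS\,\mathrm d\mu$. Integration over $S$ gives \eqref{intensity}.

Now let $U$ be a finite union of intervals bounded away from $0$, and let $Y_o$ indicate that $o$ is a center with $\tau_o/\sigma\in U$. The variable $Y_o$ is independent of the family of all $Y_{o'}$ at distance more than $4\ell$ on the ring. By \cite[Theorem 1]{AGG89}, the total variation distance between $\sum_oY_o$ and a Poisson variable of the same mean is at most
\[
2\sum_{|o-o'|\le4\ell}\EE Y_o\,\EE Y_{o'}+2\sum_{0<|o-o'|\le4\ell}\EE[Y_oY_{o'}].
\]
The first sum is $O(\ell/N)$. Distinct centers are more than $r$ apart, so the second is $O(\ell\e^{-cr})$ by Lemma~\ref{L:tail}. Hence the means and the void probabilities converge, and Kallenberg's criterion \cite[Proposition 3.22]{Res87} gives the convergence of the point process. The two largest limit points are $(\Gamma_i/c_*)^{-1/(2\lambda)}$, where $\Gamma_1<\Gamma_2$ are the first points of a unit-rate Poisson process. Since $\Gamma_1/\Gamma_2$ is uniform, both formulas follow.
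\end{proof}

\section{Current bounds}\label{S:bounds}

In this section the environment is fixed and good, and all estimates are uniform over good environments. For a center $o$ we set
\[
I_o:=(o-L,o+L],\qquad j_o:=j(I_o),\qquad j_*:=\min_oj_o .
\]
Lemma~\ref{L:mon} gives the upper bound $J_N\le j_*$. We first evaluate it.

\begin{prop}[Capacity of one trap]\label{P:cap}
Every center satisfies $j_o\tau_o=1+O(\e^{-cr})$.
\end{prop}
\begin{proof}
\emph{Step 1: an exact identity.} Write $I_o=(a,b]$ and define
\[
\hat A_x:=\sum_{y=a}^{x-1}\frac{\e^{V(x)-V(y+1)}}{p_y},\qquad
\hat B_x:=\sum_{y=x}^{b}\frac{\e^{V(y)-V(x)}}{p_y},\qquad S:=(\hat A_o\hat B_o)^{1/2}.
\]
Then $p_x\hat A_{x+1}-q_x\hat A_x=1=p_x\hat B_x-q_x\hat B_{x+1}$. Let $m$ be the product measure on $\{0,1\}^{I_o}$ with densities
\[
m_x:=\frac{S}{S+\hat A_x}\quad(x\le o),\qquad m_x:=\frac{\hat B_x}{S+\hat B_x}\quad(x\ge o).
\]
The two formulas agree at $o$. They give $m_a=1$ and $m_{b+1}=0$, in line with our convention for the open process. The recursions yield
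\begin{equation}\label{flow}
p_xm_x(1-m_{x+1})-q_x(1-m_x)m_{x+1}=\frac1S
\begin{cases}m_xm_{x+1},&a\le x<o,\\(1-m_x)(1-m_{x+1}),&o\le x\le b.\end{cases}
\end{equation}
Let $F$ be a function of $\eta$ plus a multiple of $u(a)$, and let $\nabla_xF(\eta)$ be its increment under a right jump across $x$. Let $\beta$ be any function of the particle number. In $m[\beta\gen F]$, pair each right jump across an interior bond with its reverse, which has the same value of $\beta$. Jumps across $a$ and $b$ have no reverse. By \eqref{flow},
\begin{equation}\label{identity}
S\,m[\beta\gen F]=\sum_\xi m(\xi)\big\{\beta(|\xi|+1)\,\Sigma^+F(\xi)+\beta(|\xi|-1)\,\Sigma^-F(\xi)\big\},
\end{equation}
where
\[
\Sigma^+F(\xi):=\sum_{x=o}^b\one_{\{\xi_x=\xi_{x+1}=0\}}\nabla_xF(\xi+x),\qquad
\Sigma^-F(\xi):=\sum_{x=a}^{o-1}\one_{\{\xi_x=\xi_{x+1}=1\}}\nabla_xF(\xi-(x+1)).
\]

\emph{Step 2: typical configurations.} Call $\xi$ \emph{$n$-tame} if $\xi_x=1$ for $x<o-n$ and $\xi_x=0$ for $x>o+n$. By (E1) we have $\hat A_x\le A_x+1$ and $\hat B_x\le B_x+1$. For $|x-o|\le r+1$ we also have $\hat A_x\ge A_x$ and $\hat B_x\ge B_x$. Hence $S=(1+O(N^{-c}))S_o$, and (E4) and Lemma~\ref{L:geom}(ii) give
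\begin{equation}\label{tame}
m(\xi\text{ is not }r\text{-tame})\le\e^{-cr},\qquad
\frac{m_x}{1-m_x}=(1+O(N^{-c}))\,\e^{\mu_o-V(x)}\quad(|x-o|\le r+1).
\end{equation}
By \eqref{balanced}, $|\mu_o-V(o)|\le C$. Every $(r+1)$-tame configuration therefore has $m$-measure at least $\e^{-Cr^2}$.

\emph{Step 3: $\psi$ depends almost only on the particle number.} Take $\varphi$ and $\psi$ from Lemma~\ref{L:corr}. With $\beta=1$, identity \eqref{identity} gives $j_o\le CL/S$ for $F=\varphi$, and $|m[\gen\psi^2]|\le CL^2/S$ for $F=\psi^2$. By \eqref{flow} at $x=a$, we also have $m[|\gen\psi|]\le j_o+1/S$. Consequently,
\[
m[\gen\psi^2-2\psi\gen\psi]\le CL^2/S .
\]
The integrand is the sum over all possible jumps of the rate times the squared increment of $\psi$. A jump from an $(r+1)$-tame configuration thus changes $\psi$ by at most $CL\e^{Cr^2}S^{-1/2}\le N^{-c}$. Two such configurations with the same particle number are connected by $O(r^2)$ jumps through such configurations. So there are numbers $\psi_i$ with
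\[
\psi(\xi)=\psi_{|\xi|}+O(N^{-c})\qquad\text{for all $(r+1)$-tame }\xi .
\]

\emph{Step 4: telescoping.} Let $\xi$ be $r$-tame with $i$ particles. In $\Sigma^+\varphi(\xi)$, the terms with $x\le o+r$ are $O(N^{-c})$. The remaining terms add up to $\psi(\xi)-\psi(\xi+(o+r+1))$. The sum $\Sigma^-\varphi(\xi)$ is treated in the same way, except that the jump across $a$ also raises $u(a)$ by one. Thus
\[
\Sigma^+\varphi(\xi)=\psi_i-\psi_{i+1}+O(N^{-c}),\qquad
\Sigma^-\varphi(\xi)=1+\psi_i-\psi_{i-1}+O(N^{-c}).
\]
For all other $\xi$ both sums are $O(L)$. Now use \eqref{identity} with $F=\varphi$ and
\[
\beta(i):=m(\xi\text{ is $r$-tame and }|\xi|=i).
\]
The numbers $\psi_i$ cancel, because
\[
\sum_i\beta(i)\beta(i+1)(\psi_i-\psi_{i+1})+\sum_i\beta(i)\beta(i-1)(\psi_i-\psi_{i-1})=0 .
\]
What remains is
\[
Sj_o\Big(\sum_i\beta(i)^2+O(\e^{-cr})\Big)=\sum_i\beta(i)\beta(i+1)+O(\e^{-cr}).
\]
By \eqref{tame}, a translate of $\beta$ is within $O(\e^{-cr})$ in total variation of the law $P_v$ that defines $\chi_o$. That law has $2r+2$ atoms, so $\sum_iP_v(i)^2\ge1/(2r+2)$. Hence $Sj_o=\chi_o+O(\e^{-cr})$, and \eqref{chibound} completes the proof.
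\end{proof}

The matching lower bound on $J_N$ needs three lemmas. We consider only times up to $t_{\max}:=N^{1+1/\lambda}$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\e^{-c\ell}$, uniformly in the initial state. Polynomially many such statements may be used together, also at stopping times.

\begin{lemma}\label{L:return}
For the ring process and for every closed process, w.o.p.\ no particle is ever more than $\ell$ sites to the left of one of its earlier positions, and no hole is ever more than $\ell$ sites to the right of one of its earlier positions. In particular, $u_t\ge u_s-\ell$ for all $s\le t\le t_{\max}$.
\end{lemma}
\begin{proof}
Fix a particle, initially at $x+1$. On the ring, put $n:=k$ and $I':=(x+k-N,x+k]$. In a closed interval $(a,b]$, let $n$ and $n'$ be the numbers of particles in $(x,b]$ and $(a,x]$, and put $I':=(a+n',x+n]$. Lower the initial state by distributing the fixed particle and the $n-1$ particles ahead of it according to the reversible measure $\pi$ on $I'$. In the closed case, pack the other particles against the left end. Erase the up-clocks at the end bonds of $I'$. By Lemma~\ref{L:mon}(i) the new process stays below the original one.

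Let $\mathcal B$ be the set of configurations on $I'$ with a particle at a site $\le x-\ell$. Until it enters $\mathcal B$, the new process is the stationary closed process on $I'$, since no left jump across an end bond is possible. On the ring this uses $N-k>\ell$. A configuration in $\mathcal B$ has a hole in $(x,x+n]$. By (E1), moving its leftmost particle there multiplies $\pi$ by at least $\e^{\kappa\ell}$. Hence $\pi(\mathcal B)\le N^2\e^{-\kappa\ell}$. The total jump rate is at most $2N$, so the stationary process visits $\mathcal B$ by time $t_{\max}$ with probability at most $(1+2Nt_{\max})\pi(\mathcal B)$.

Apply this to every particle, at time zero and after every ring of a clock. The statement for holes follows by reflecting space and exchanging particles with holes, which preserves (E1).
\end{proof}

\begin{lemma}\label{L:shallow}
Let $(a,b]$ be shallow with $b-a\le2R$. Then w.o.p.\ the ring process satisfies
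\[
u_{t_0}(x)\ge\min\{u_0(a),\,u_0(b)+b-x\}-9\ell\qquad(a\le x\le b).
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{P:app} and Lemma~\ref{L:return}, the closed process started from $u_0$ satisfies this bound with $8\ell$ in place of $9\ell$. By Lemmas~\ref{L:return} and~\ref{L:mon}(ii), it stays below $u_t+\ell$.
\end{proof}

The next lemma shows that open and closed boundaries give the same answer at a trap. Let $Y$ and $X$ be the open and the closed process on $I_o$, both started from the \emph{step} $x\mapsto\max\{o-x,0\}$. The step is the largest height function that vanishes at $o$. It is also the smallest one with the boundary values $L$ and $0$. Put $\zeta:=\inf\{t:Y_t(o)=w\}$.

\begin{lemma}\label{L:infl}
We have $\mathbf E\zeta\le w/j_o$. Moreover, w.o.p.\ $X_t(o)=Y_t(o)$ for all $t\le\min\{\zeta,t_{\max}\}$.
\end{lemma}
\begin{proof}
Since $Y_{\zeta\wedge t}\le Y_0+w$, Lemma~\ref{L:corr} and optional stopping give
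\[
j_o\,\mathbf E[\zeta\wedge t]=\mathbf E\varphi(Y_{\zeta\wedge t})-\varphi(Y_0)\le w .
\]

For the second claim, suppose that $X$ has the property of Lemma~\ref{L:return}. Recall that $X\le Y$. An interior update creates a discrepancy only next to an existing one. Before the first discrepancy at $o$, the bonds at which $X$ and $Y$ have ever differed therefore form two intervals, which grow from $o\pm L$ in unit steps. One of them must make $L-1$ steps before a discrepancy at $o$ is possible.

Just before the right interval grows from $f$ to $f-1$, we have $X(f-1)=Y(f-1)$ and $X(f)<Y(f)$. So $X$ has a particle at the site $f>o$. The successive values of $f$ decrease, and hence one particle accounts for at most $\ell+1$ steps. As long as $X(o)\le w$, at most $w$ different particles have been to the right of $o$. The right interval thus makes at most $w(\ell+1)<L-1$ steps. The same argument with holes applies on the left.
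\end{proof}

For $\delta>0$, a \emph{$\delta$-profile} is a function $g:\Z\to\mathbb R$ with $g(x+N)=g(x)-k$ and $\delta\le g(x-1)-g(x)\le1-\delta$. Given $g$, put
\[
M(u):=\min_x\big(u(x)-g(x)\big),\qquad D_o:=u(o)-g(o)-M(u)\ge0 .
\]
The quantity $D_o$ depends only on the configuration $\eta$. We set $T:=L/j_*$. By (E3) and Proposition~\ref{P:cap}, $\ell^3\sigma/2\le T\le2\ell^5\sigma$.

\begin{prop}\label{P:lower}
Fix $\delta,\varepsilon>0$. For large $N$, every $\delta$-profile satisfies
\[
J_NT\ge\nu[\Lambda]-\varepsilon L,\qquad\text{where}\quad
\Lambda:=\min\Big\{2L,\ \min_o\max\{j_oT,D_o\}\Big\}.
\]
\end{prop}
\begin{proof}
We may assume $\varepsilon<1/10$. We show that for every initial state, w.o.p.
\begin{equation}\label{growth}
M(u_T)-M(u_0)\ge\Lambda-10\varepsilon L ,
\end{equation}
with $\Lambda$ evaluated at time zero. This suffices. Indeed, $M(u)-u(0)$ is a function of $\eta$, so the left-hand side has mean $J_NT$ in the stationary process. Its modulus is at most the number of clock rings up to time $T$, so the exceptional event contributes $o(1)$ by the Cauchy--Schwarz inequality. It then remains to rename $\varepsilon$.

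Add a constant to $g$ so that $M(u_0)=0$. By Lemma~\ref{L:return}, w.o.p.\ $u_t\ge g-\ell$ at all times.

\emph{Step 1: one cycle at a center.} Fix a center $o$ and put $j:=\min\{j_o,2j_*\}$, so that $L\le jT\le2L$. Suppose that $u_s(o)\ge G$ at a stopping time $s$, where $G\le g(o)+2L$. The intervals $(o-R,o-\ell]$ and $(o+\ell,o+R]$ are shallow by Lemma~\ref{L:geom}(i). At their inner ends, $u_s(o-\ell)\ge G$ and $u_s(o+\ell)\ge G-\ell$. At their outer ends,
\[
\min\{u_s(o-R),\,u_s(o+R)+R\}\ge g(o)+\delta R-\ell\ge G+L .
\]
Lemma~\ref{L:shallow} therefore gives
\[
u_{s+t_0}(o-L)\ge G+L-10\ell,\qquad u_{s+t_0}(o+L)\ge G-10\ell .
\]
At time $s+t_0$, start $X$ and $Y$ from the step. By Lemmas~\ref{L:return} and~\ref{L:mon}(ii), the ring process stays above $G-11\ell+X$. End the cycle after the further time $\min\{\zeta,w/(\varepsilon j)\}$, and call it \emph{successful} if $\zeta\le w/(\varepsilon j)$. We always have $X(o)\ge0$. By Lemma~\ref{L:infl}, at the end of the cycle w.o.p.
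\[
u(o)\ge G-11\ell+w\one_{\{\text{success}\}} .
\]

\emph{Step 2: many cycles.} Starting from $s=0$ and $G=g(o)$, perform $n:=\lfloor(1-2\varepsilon)jT/w\rfloor$ cycles in succession. Then $\ell^2/2\le n\le2\ell^2$, and $G\le g(o)+2L$ throughout. The durations and success indicators of different cycles are i.i.d.\ by the strong Markov property of the clocks. Since $\mathbf E\zeta\le w/j$, a cycle fails with probability at most $\varepsilon$. By Hoeffding's inequality, w.o.p.\ at least $(1-2\varepsilon)n$ cycles succeed, and the total duration is at most
\[
nt_0+(1+\varepsilon)nw/j\le T-t_0 .
\]
Put $s:=T-t_0$. With Lemma~\ref{L:return} we conclude
\[
u_s(o)-g(o)\ge(1-2\varepsilon)nw-11\ell n-\ell\ge jT-9\varepsilon L .
\]
The same lemma gives $u_s(o)-g(o)\ge D_o-\ell$. Hence w.o.p.\ all centers satisfy
\[
u_s(o)-g(o)\ge\Lambda':=\Lambda-9\varepsilon L .
\]

\emph{Step 3: all other bonds.} The function $u_s-g$ is $1$-Lipschitz. Within distance $\ell$ of a center we thus have $u_s-g\ge\Lambda'-\ell$, and hence $u_T-g\ge\Lambda'-2\ell$. For any other $x$, let $o_-<x<o_+$ be the adjacent centers in the periodic environment, and put
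\[
a:=\max\{x-R,\,o_-+\ell\},\qquad b:=\min\{x+R,\,o_+-\ell\}.
\]
The interval $(a,b]$ is shallow. Both $u_s(a)$ and $u_s(b)+b-x$ are at least $g(x)+\Lambda'-\ell$. For an endpoint $x\pm R$ this follows from $u_s\ge g-\ell$ and $\delta R\ge2L$. For an endpoint near a center it follows from the preceding bound and the slope of $g$. Lemma~\ref{L:shallow} now gives $u_T(x)-g(x)\ge\Lambda'-10\ell$, which proves \eqref{growth}.
\end{proof}

\section{Main results}\label{S:main}

We keep the assumptions of Section~\ref{S:model}: the rates are i.i.d.\ in $[\alpha,1]^2$, $\EE\ln\rho_1<0$, $\PP(\rho_1>1)>0$, and $k/N$ stays bounded away from $0$ and $1$. The first result identifies the current in terms of the environment. It holds for arithmetic and non-arithmetic disorder.

\begin{theorem}[One trap determines the current]\label{T:main}
As $N\to\infty$, $J_N\,\tau^{(1)}\to1$ in $\PP$-probability. The same holds with $J_N$ replaced by the current $j((0,N-1])$ of the segment between a full and an empty reservoir.
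\end{theorem}
\begin{proof}
By Proposition~\ref{P:good} we may assume that the environment is good. Apply Proposition~\ref{P:lower} with $g(x)=-kx/N$. Since $\Lambda\ge L=j_*T$, we get $(1-\varepsilon)j_*\le J_N\le j_*$ for every $\varepsilon>0$ and large $N$. Proposition~\ref{P:cap} gives $j_*\tau^{(1)}\to1$.

By \eqref{balanced} and Lemma~\ref{L:tail}, the probability that a center lies within distance $2L$ of $0$ is at most $CL\sigma_0^{-2\lambda}\to0$. If there is none, Lemma~\ref{L:mon}(iii) gives $J_N\le j((0,N-1])\le j_*$.
\end{proof}

\begin{cor}[Order and limit law of the current]\label{C:law}
We have
\[
\lim_{s\to\infty}\liminf_{N\to\infty}\PP\big(1/s\le N^{1/(2\lambda)}J_N\le s\big)=1 .
\]
If the disorder is non-arithmetic, then for all $s>0$,
\[
\lim_{N\to\infty}\PP\big(N^{1/(2\lambda)}J_N>s\big)=\exp(-c_*s^{2\lambda}).
\]
The constant $c_*$ is given by \eqref{cstar} and does not depend on the particle density.
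\end{cor}
\begin{proof}
Combine Theorem~\ref{T:main} with Propositions~\ref{P:good} and~\ref{P:poisson}.
\end{proof}

Finally, the gap between $\tau^{(1)}$ and $\tau^{(2)}$ forces the particles to condense behind one trap.

\begin{cor}[A single jam]\label{C:jam}
Let the disorder be non-arithmetic. For every $\gamma>0$,
\[
\nu\Big(\sum_{x\in(o^{(1)}-k,\,o^{(1)}]}\eta_x\ge(1-\gamma)k\Big)\longrightarrow1\qquad\text{in $\PP$-probability}.
\]
\end{cor}
\begin{proof}
We may assume $\gamma\le\vartheta$. Write $o=o^{(1)}$. Choose $g$ so that $g(x-1)-g(x)$ equals $1-\gamma/2$ on the $k$ sites of $(o-k,o]$ and equals $\gamma k/(2(N-k))$ on the other sites. This is a $\delta$-profile with $\delta=\gamma\vartheta/2$. If $D_o<2L$, then
\[
\sum_{x\in(o-k,o]}\eta_x=u(o-k)-u(o)\ge g(o-k)-g(o)-2L\ge(1-\gamma)k .
\]
It is thus enough to show that $\nu(D_o\ge2L)\to0$ in probability.

Fix $y\in(0,1)$, and suppose that the environment is good and $\tau^{(1)}>(1+2y)\tau^{(2)}$. By Proposition~\ref{P:cap}, every other center $o'$ on the ring has $j_{o'}\ge(1+y)j_*$. Hence $\Lambda\ge L+yL\one_{\{D_o\ge2L\}}$. Since $J_NT\le L$, Proposition~\ref{P:lower} yields
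\[
\nu(D_o\ge2L)\le\varepsilon/y
\]
for every $\varepsilon>0$ and large $N$. By Propositions~\ref{P:good} and~\ref{P:poisson}, the environments considered have probability tending to $(1+2y)^{-2\lambda}$. Letting $y\searrow0$ completes the proof.
\end{proof}

\appendix
\section{Transport through shallow intervals}\label{S:app}

We prove the estimate that was used in Lemma~\ref{L:shallow}. The environment is good, and $I=(a,b]$ is shallow with $n\le2R$ sites. Fix a particle number strictly between $0$ and $n$, the other cases being trivial. Let $\pi$ and $\mathcal E$ be the reversible measure and the Dirichlet form of the closed process. For a function $f$ and distinct sites $x,y\in I$, put
\[
\mathcal D_{x,y}:=\sum_{\xi}\min\{\pi(\xi+x),\pi(\xi+y)\}\,\big(f(\xi+x)-f(\xi+y)\big)^2,
\]
where $\xi$ has one particle less and $\xi_x=\xi_y=0$. We have $\sum_x\mathcal D_{x,x+1}\le\mathcal E(f)/\alpha$.

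\begin{lemma}\label{L:chain}
Let $z_0,\dots,z_s$ be distinct sites of $I$, in any spatial order. Put $v_i:=V(z_i)$ and
\[
\Phi:=\max_{i'\le i\le i''}(v_{i'}+v_{i''}-v_i)-\max\{v_0,v_s\}.
\]
Then $\mathcal D_{z_0,z_s}\le n^3\e^{\Phi}\sum_{i=1}^s\mathcal D_{z_{i-1},z_i}$. The same holds with $\Phi$ computed from $-V$.
\end{lemma}
\begin{proof}
Fix $\xi$. Let $i'<i''$ be consecutive indices of sites $z_i$ that are empty in $\xi$. Join $\xi+z_{i'}$ to $\xi+z_{i''}$ through the configurations
\[
\xi+z_{i'}+z_{i''}-z_i,\qquad i=i'',\,i''-1,\dots,i' .
\]
Concatenation gives a path from $\xi+z_0$ to $\xi+z_s$ that uses each exchange $(z_{i-1},z_i)$ once. Every configuration on it has $\pi$-measure at least $\e^{-\Phi}\min\{\pi(\xi+z_0),\pi(\xi+z_s)\}$. A step of the path together with $(i',i'')$ determines $\xi$, so each step is used by at most $n^2$ paths. The Cauchy--Schwarz inequality gives the first claim. Exchanging particles and holes replaces $V$ by $-V$ and leaves $\mathcal D_{x,y}$ unchanged, which gives the second.
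\end{proof}

Call a site \emph{$t$-mobile} if it is not an endpoint of a subinterval of $I$ with rise larger than $t$. The next lemma shows that a rise of $2h$ costs only $\e^h$ between mobile sites.

\begin{lemma}\label{L:mobile}
If $x<y$ are $h$-mobile and $V(x)>V(y)$, then $\mathcal D_{x,y}\le Cn^{10}\e^h\mathcal E(f)$.
\end{lemma}
\begin{proof}
First let $z<z'$ be $(h+K)$-mobile with $|V(z)-V(z')|\le K$. We claim that
\begin{equation}\label{level}
\mathcal D_{z,z'}\le Cn^6\e^h\mathcal E(f).
\end{equation}
Put $v:=V(z)$. By mobility, $|V-v|\le h+2K$ on $[z,z']$. Apply Lemma~\ref{L:chain} to the sites of $[z,z']$ with $|V-v|\le K$, listed from left to right. Here $\Phi\le4K$. Between two consecutive such sites, $V-v$ does not change sign. For each consecutive pair, apply Lemma~\ref{L:chain} again, now to the nearest-neighbor chain joining them. Use $-V$ if the sign is positive, and $V$ otherwise. In both cases $\Phi\le h+5K$. This proves \eqref{level}.

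Next we show that for every real $v$ with $V(y)\le v\le V(x)$ there is an $(h+K)$-mobile site $z$ with $|V(z)-v|\le K/2$. Within $I$, put
\[
x':=\max\big(\{x\}\cup\{V>v+h\}\big),\qquad y':=\min\big(\{y\}\cup\{V<v-h\}\big).
\]
Since $x<y$ are $h$-mobile and $I$ is shallow, we have $x'<y'$. Moreover $V(x')\ge v\ge V(y')$, so some $z\in[x',y']$ satisfies $|V(z)-v|\le K/2$. To the right of $z$ we have $V\le v+h$, and to the left $V\ge v-h$. Hence $z$ is $(h+K)$-mobile.

Now list $x$, then all $(h+K)$-mobile sites with potential strictly between $V(x)$ and $V(y)$ in order of nonincreasing potential, and then $y$. By the previous paragraph, consecutive potentials differ by at most $K$, so \eqref{level} applies to consecutive sites. A monotone sequence has $\Phi=0$, and Lemma~\ref{L:chain} finishes the proof.
\end{proof}

\begin{prop}\label{P:app}
For the closed process on $I$, w.o.p.\ there is a time $t\le t_0$ at which
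\[
u_t(x)\ge\min\{u_0(a),\,u_0(b)+b-x\}-7\ell\qquad\text{for all }a\le x\le b .
\]
\end{prop}
\begin{proof}
Let $\mathcal G$ be the set of configurations with a particle at an $h$-mobile site $x$ and a hole at an $h$-mobile site $y\ge x+\ell$. For each $\eta\in\mathcal G$ choose such a pair and put $\eta':=\eta-x+y$. By (E1), $V(y)\le V(x)-\kappa\ell$, and so $\pi(\eta)\le\e^{-\kappa\ell}\pi(\eta')$. If $f$ vanishes outside $\mathcal G$, Lemma~\ref{L:mobile} gives
\begin{align*}
\pi[f^2]&\le2\sum_{\eta\in\mathcal G}\pi(\eta)\big(f(\eta)-f(\eta')\big)^2+2\sum_{\eta\in\mathcal G}\pi(\eta)f(\eta')^2\\
&\le Cn^{12}\e^h\mathcal E(f)+2n^2\e^{-\kappa\ell}\pi[f^2].
\end{align*}
The lowest Dirichlet eigenvalue of $\mathcal G$ is therefore at least $cR^{-12}\e^{-h}$. By the spectral theorem, the process started from $\eta$ stays in $\mathcal G$ until time $t_0=R^{15}\e^h$ with probability at most
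\[
\pi(\eta)^{-1/2}\e^{-cR^3}\le\e^{CR^2-cR^3}.
\]

It remains to check the inequality for $\eta\notin\mathcal G$. By (E1), an interval of rise larger than $h$ has at most $\ell$ sites. By (E2), a maximal disjoint family of such intervals in $I$ has at most two members. Hence all but at most $6\ell$ sites of $I$ are $h$-mobile. For each bond $x$, either there is no particle on an $h$-mobile site $\le x$, or there is no hole on an $h$-mobile site $\ge x+\ell$. In the first case $u(a)-u(x)\le6\ell$. In the second case the number of holes in $(x,b]$, which equals $u(b)+b-x-u(x)$, is at most $7\ell$.
\end{proof}

\end{document}
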